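\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}

\title[Conditional correlations of determinantal processes on $\Z^2$]{Exponential decay of conditional correlations in real determinantal processes on $\Z^2$, and an area law for monitored fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a determinantal process on $\Z^2$ whose kernel is a real, exponentially decaying projection, we prove that the kernel obtained by observing the process on an arbitrary set still decays exponentially in mean. No smallness is required. It follows that a chain of free fermions with real hopping, arbitrary density measurements and arbitrarily weak monitored loss and gain obeys an area law and purifies in logarithmic time. Such a chain therefore has no measurement-induced phase transition. The main ingredient is an adaptive order of observation that forces an effective conductance to vanish.
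\end{abstract}

\maketitle

\section{Introduction}

Many two-dimensional nonlinear sigma models are expected to generate a mass at every coupling. Exponential decay was recently obtained for the $O(n)$ models in \cite{OAIa} and for the $H^{2|2}$ model by Wang and Zeng \cite{WZ}. Pure point spectrum for the planar Anderson model with uniform potential was obtained in \cite{OAIb}. The last two proofs follow a mean effective conductance. In the $H^{2|2}$ model, conditioning on the potential at one vertex acts on the edge weights as a random star--mesh transformation, a structure behind the monotonicity theorem of \cite{Pou}. Sabot \cite{Sab} noticed a very similar evolution in the Anderson model with Cauchy potential.

We study the fermionic counterpart of these problems, in which the disorder is produced by measurement and is weighted by a squared determinant. Its best known instance is a chain of free fermions under repeated measurement \cite{CTD}. The question is whether weak monitoring permits a phase with unbounded entanglement.

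A phase with logarithmic entanglement was reported in \cite{ABD}. The replica analyses of \cite{PPGM,FPBN} lead instead to a planar sigma model, and predict an area law beyond an exponentially large length. The same prediction is made in \cite{SFS} when the monitored events are losses and gains of particles. On the rigorous side, polynomial bounds on the purification time of Gaussian dynamics are given in \cite{FHH}. We know of no proof of an area law at weak monitoring. The related question of the entanglement created by measuring a planar insulator is studied in \cite{LYZSH}.

We prove exponential decay of the conditional kernel for every real, exponentially decaying projection on $\Z^2$. This covers the ground states of gapped tight-binding Hamiltonians with real hopping. It gives the area law for monitored chains at every positive rate of loss and gain, whatever the rate of density measurements. It also gives an analogue of the Green function estimate of \cite{WZ}. We do not settle the chain with exactly zero loss and gain, nor the case of complex hopping.

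The passage from a conductance bound on an annulus to exponential decay by a Simon--Lieb argument follows \cite{WZ}, after \cite{Sim,Lie,ASFH}. The idea of showing that the energy of affine data vanishes appears in \cite{OAIb}, whose single-port identity has the same form as our \eqref{eq:energy}. Those papers vary a continuous coupling or a continuous potential. Here the outcomes are binary and their law depends on the state, and we use a different mechanism to make the energy vanish.

Section 2 contains the statements. Section 3 collects facts on determinantal processes, and Section 4 computes the effect of one observation on the conductances. Section 5 bounds the conductance of an annulus. The theorems are deduced in Section 6.

\section{Definitions, main results, and proof overview}

On $\Z^2$ we write $|z|$ for the maximum norm and $\Lambda_r(z)=\{z':|z'-z|\le r\}$. The symbol $\|\cdot\|$ is the Euclidean norm of a vector or the Hilbert--Schmidt norm of a matrix. The letter $C$ denotes absolute constants.

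Let $\cX$ be a finite set of \emph{modes}, each mode $a$ sitting at a site $z_a\in\Z^2$. A set of sites is identified with the set of modes sitting there. Let $P$ be the orthogonal projection onto a subspace $\cU\subset\R^{\cX}$, and put $P^\perp=1-P$. The determinantal process with kernel $P$ is the random set $\eta\subset\cX$ with $\PP(A\subset\eta)=\det P_{AA}$. We write $\eta_a=\mathbf 1_{a\in\eta}$.

Given $\eta\cap\Omega$, the process outside $\Omega$ is determinantal, and its kernel $P^\Omega$ is the projection onto
\[
\{u|_{\cX\setminus\Omega}:\ u\in\cU,\ u=0\text{ on }\eta\cap\Omega\};
\]
see \cite{Lyo}. We extend $P^\Omega$ to $\cX$ by the diagonal entries $\eta_a$, $a\in\Omega$. In physical terms, $P$ is the correlation matrix of the Slater determinant with occupied space $\cU$. Measuring the occupation numbers in $\Omega$ samples $\eta\cap\Omega$ and leaves the Slater determinant with correlation matrix $P^\Omega$.

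\begin{theo}\label{th:main}
Let $g\ge1$. Suppose that each site carries at most $g$ modes, and that the real projection $P$ satisfies $|P_{ab}|\le2e^{-|z_a-z_b|/g}$. Then, for all $\Omega\subset\cX$ and $a,b\notin\Omega$,
\[
\E|P^\Omega_{ab}|\le Ce^{-|z_a-z_b|/\xi},\qquad \xi=\exp(Cg^C).
\]
\end{theo}

The first consequence concerns Green functions.

\begin{theo}\label{th:green}
Let $V\subset\Z^2$ be finite and $\lambda\ge1$. Let $B$ be a real $V\times V$ matrix with $|B_{ij}|\le\lambda\mathbf 1_{|i-j|\le1}$. Sample $I,J\subset V$ of equal size with probability proportional to $(\det B_{IJ})^2$. Then, for all $i,j\in V$,
\[
\E\bigl[\,|(B_{IJ})^{-1}(j,i)|;\ i\in I,\ j\in J\bigr]\le Ce^{-|i-j|/\xi},\qquad \xi=\exp(C\lambda^C).
\]
\end{theo}

For the second, consider fermions $c_1,\dots,c_L$ on a chain and fix $0<\epsilon<1$. One time step consists of three operations.
\begin{enumerate}
\item The chain is cut into blocks of one or two adjacent sites. A real orthogonal one-particle transformation is applied in each block.
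\item The occupation numbers of some set of sites are measured.
\item Each site is coupled to a fresh empty mode and then to a fresh occupied mode, each time by a rotation of angle $\arcsin\sqrt\epsilon$. Both fresh modes are then measured.
\end{enumerate}
The blocks, the transformations and the measured sets are arbitrary. They are fixed in advance and may depend on the step. Outcomes follow the Born rule and are all recorded. Operation (3) removes and then adds a particle, each with probability at most $\epsilon$. The usual hopping gate $\exp(\mathrm i\alpha(c_j^\dagger c_{j+1}+c_{j+1}^\dagger c_j))$ is allowed in (1), since it becomes real under $c_j\mapsto\mathrm i^jc_j$.

Write $\langle\cdot\rangle_t$ for the state after $t$ steps, given the outcomes. Let $\mathrm{Ent}_t(A)$ be the von Neumann entropy of its restriction to $A$.

\begin{theo}\label{th:chain}
Put $\xi=\exp(C\epsilon^{-C})$. If the initial state is a particle configuration, then for all $L$, $t$, $i$, $j$ and every interval $A$,
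\[
\E|\langle c_i^\dagger c_j\rangle_t|\le Ce^{-|i-j|/\xi},\qquad \E\,\mathrm{Ent}_t(A)\le C\xi^2 .
\]
If the initial state is maximally mixed, then $\E\,\mathrm{Ent}_t(\{1,\dots,L\})\le C\xi Le^{-t/\xi}$.
\end{theo}

\subsection{Proof overview}
Regard $P_{ac}^2$ as the conductance of an edge $\{a,c\}$. The Dirichlet energy of $f$ is then the variance of $\sum_af_a\eta_a$, so observations decrease it in mean. We follow the energy of the coordinate functions, which is initially at most proportional to the area.

The modes of an annulus may be observed in any order, and we may begin with noisy observations. At scale $2^j$ we reveal the modes whose edges are shorter than $2^j$ on average, and we concentrate the remaining uncertainty on few modes. This leaves a bounded number of relevant modes in a typical square of that scale. Here we use that the dimension is two.

For a bounded number of modes, Lemma~\ref{lem:three} yields an alternative. Either three more observations lower the energy by a definite amount, or the energy in the square is small. This is where the reality of $P$ is needed. The first case cannot prevail at every scale, so a large annulus has small conductance. Finally, Lemma~\ref{lem:glue} has no factor depending on the number of modes. One insulating annulus is therefore enough for the Simon--Lieb iteration.

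\section{Determinantal processes on finite sets}

\subsection{Noisy observation of one mode}
Put $\tau_y=P_{yy}(1-P_{yy})$, and call $y$ \emph{frozen} if $\tau_y=0$. The following is one step of a localization scheme in the sense of \cite{CE}.

\begin{lemm}\label{lem:move}
Suppose that $y$ is not frozen, and put $p=P_{yy}$. Let $\zeta$ be a centred random variable such that $p'=p+\tau_y\zeta\in[0,1]$. It can be coupled with $\eta$ so that it depends on $\eta$ only through $\eta_y$, and so that, given $\zeta$, the process is determinantal with the real projection kernel
\begin{equation}\label{eq:update}
P'_{yy}=p',\qquad P'_{ay}=\sqrt{\tau_y'/\tau_y}\,P_{ay},\qquad
P'_{ac}=P_{ac}-\zeta P_{ay}P_{yc}\quad(a,c\ne y),
\end{equation}
where $\tau_y'=p'(1-p')$.
\end{lemm}

\begin{proof}
Let $\cU_0=\{u\in\cU:u_y=0\}$. Then $\cU$ is spanned by $\cU_0$ and $\sqrt p\,\delta_y+\sqrt{1-p}\,\chi$, where $\chi$ is a unit vector orthogonal to $\cU_0$ and $\delta_y$. Replacing $p$ by $p'$ gives a subspace with projection \eqref{eq:update}. The probability of a configuration is a squared minor of an orthonormal basis. Hence the law with kernel $P'$ is
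\[
p'\,\PP(\,\cdot\mid\eta_y=1)+(1-p')\,\PP(\,\cdot\mid\eta_y=0).
\]
Sample $\zeta$ first and then $\eta$ from this law, and use $\E p'=p$.
\end{proof}

We call the observation of $\zeta$ a \emph{move} at $y$, and $v=\E\zeta^2$ its variance. Primes denote quantities after a move.

\subsection{A first moment bound}

\begin{lemm}\label{lem:glue}
If $W$ is disjoint from $A\cup\{b\}$, then $\E\|P^W_{Ab}-P_{Ab}\|\le3\|P_{AW}\|\,\|P_{Wb}\|$.
\end{lemm}

\begin{proof}
For every symmetric matrix $0\le K\le1$ on $W$, the numbers
\[
\PP^K(\omega)=(-1)^{|W\setminus\omega|}\det(K-\mathbf 1_{W\setminus\omega}),\qquad\omega\subset W,
\]
form a probability distribution \cite{Lyo}. The law of $\omega=\eta\cap W$ corresponds to $K=P_{WW}$. Put $H=P_{WW}-\mathbf 1_{W\setminus\omega}$. Observing the modes of $W$ one by one performs Gaussian elimination, by \eqref{eq:update}. Thus $P^W_{Ab}-P_{Ab}=-P_{AW}H^{-1}P_{Wb}$.

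For a unit vector $u$, the number $\det(H+uu^{\mathsf T})-\det H$ depends only on the compression of $H$ to $u^\perp$. When $H$ is invertible it equals $\det H\,\langle u,H^{-1}u\rangle$. Let $K_0=(1-uu^{\mathsf T})P_{WW}(1-uu^{\mathsf T})$ and $K_1=K_0+uu^{\mathsf T}$. Both lie between $0$ and $1$, and $K_0$ has the same compression as $P_{WW}$. Therefore
\[
\E|\langle u,H^{-1}u\rangle|\le\sum_\omega|\PP^{K_1}(\omega)-\PP^{K_0}(\omega)|\le2 .
\]
Polarization gives $\E|\langle u,H^{-1}w\rangle|\le2\|u\|\|w\|$ for all $u,w$. Take $w=P_{Wb}$ and $u=P_{WA}G$, where $G$ is an independent standard Gaussian vector. Since $\E|\langle G,m\rangle|=\sqrt{2/\pi}\,\|m\|$, the claim follows with constant $\sqrt{2\pi}<3$.
\end{proof}

\subsection{Decay from a local current}
The next lemma is a form of the Combes--Thomas argument \cite{CT}.

\begin{lemm}\label{lem:CT}
Let $\lambda\ge1$. Let $\Gamma$ be a real matrix whose rows and columns have $\ell^1$ norms at most $\lambda$, with $\Gamma_{ac}=0$ for $|z_a-z_c|>1$. Suppose that, for all $u\in\cU$, $w\in\cU^\perp$ and $f:\Z^2\to\R$,
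\begin{equation}\label{eq:current}
\sum_af(z_a)w_au_a=\sum_{a,c}\bigl(f(z_a)-f(z_c)\bigr)w_a\Gamma_{ac}u_c .
\end{equation}
Then $|P_{ab}|\le2e^{-|z_a-z_b|/(5\lambda)}$.
\end{lemm}

\begin{proof}
Put $h(z)=|z-z_b|/(5\lambda)$ and take $f=e^{2h}$. Schur's test gives
\[
|\langle e^hw,e^hu\rangle|\le2\lambda\sinh\bigl(\tfrac1{5\lambda}\bigr)\|e^hw\|\|e^hu\|\le\tfrac12\|e^hw\|\|e^hu\|.
\]
Hence $\|e^h(u+w)\|^2\ge\frac34\|e^hu\|^2$. Apply this to $u=P\delta_b$ and $w=P^\perp\delta_b$.
\end{proof}

\section{Effective conductance estimates}

Put $T_{ac}=P_{ac}^2$ for $a\ne c$, and $T_{aa}=0$. Since $P^2=P$, we have $\sum_cT_{ac}=\tau_a$. For $f:\cX\to\R^n$, define
\[
e_y(f)=\sum_aT_{ya}\|f_a-f_y\|^2,\qquad m_y(f)=\sum_aT_{ya}(f_a-f_y),\qquad \cE(f)=\frac12\sum_ye_y(f).
\]
For scalar $f$,
\begin{equation}\label{eq:var}
\cE(f)=\sum_af_a^2P_{aa}-\sum_{a,c}f_af_cP_{ac}^2=\operatorname{Var}\Bigl(\sum_af_a\eta_a\Bigr).
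\end{equation}
We also use the symmetric orthogonal matrix $S=P-P^\perp$.

\begin{lemm}\label{lem:energy}
For a move at $y$ with variance $v$,
\begin{equation}\label{eq:energy}
\cE'(f)=\cE(f)+\zeta\nu_y(f)-\zeta^2\|m_y(f)\|^2,\qquad|\nu_y(f)|\le e_y(f),
\end{equation}
where $\nu_y(f)$ does not depend on $\zeta$. Moreover,
\begin{equation}\label{eq:tau}
\E\tau_y'=\tau_y-v\tau_y^2,\qquad\E\tau_a'=\tau_a-vT_{ay}^2\quad(a\ne y).
\end{equation}
\end{lemm}

\begin{proof}
It suffices to treat scalar $f$ with $f_y=0$. Inserting \eqref{eq:update} into \eqref{eq:var} gives \eqref{eq:energy} with $\nu_y(f)=\langle u,Su\rangle$, where $u_a=f_aP_{ay}$. We have $\|u\|^2=e_y(f)$. Each $P'_{aa}$ has mean $P_{aa}$, so $\E\tau_a'=\tau_a-\operatorname{Var}P'_{aa}$. This is \eqref{eq:tau}.
\end{proof}

We use three kinds of moves.
\begin{itemize}
\item A \emph{reveal} observes $\eta_y$, and has $v=1/\tau_y$. For distinct $a,c\ne y$ it gives $\E T'_{ac}=T_{ac}+T_{ay}T_{yc}/\tau_y$, the star--mesh rule.
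\item A \emph{split} at level $\theta\le1/16$ applies when $0<\tau_y\le\theta$. If $p\le1/2$, it sets $p'=8\theta$ with probability $p/(8\theta)$, and $p'=0$ otherwise. If $p>1/2$, it does the same with $1-p$. Since $\min(p,1-p)\le2\tau_y$, it freezes $y$ with probability at least $3/4$, and
\begin{equation}\label{eq:split}
v\tau_y^2\le16\theta\tau_y,\qquad\E\min(\tau_y',\theta)\le\tau_y/4 .
\end{equation}
\item A \emph{shake} takes $\zeta=\pm1$ with equal probabilities. It has $v=1$ and $\tau_y'\le2\tau_y$, and it freezes no mode.
\end{itemize}

Fix a map $x:\cX\to\R^3$, and abbreviate $e_y=e_y(x)$ and $m_y=m_y(x)$. For each coordinate $x^i$, viewed as a diagonal matrix, put
\[
K^i=Px^i-x^iP,\qquad D^i=Px^iP^\perp+P^\perp x^iP .
\]
Then $D^i$ is symmetric, $K^i_{ya}=P_{ya}(x^i_a-x^i_y)$, and
\begin{equation}\label{eq:D}
K^i=-D^iS,\qquad D^i_{yy}=-2m_y(x^i),\qquad\sum_{i,a}(D^i_{ya})^2=\sum_{i,a}(K^i_{ya})^2=e_y .
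\end{equation}
A \emph{test} is a sequence of at most three shakes at prescribed modes. Its \emph{gain} is the expected decrease of $\cE(x)$ that it produces.

\begin{lemm}\label{lem:three}
Let $\ell>0$ and $0<\kappa\le1$. Let $I$ be a set of unfrozen modes with $e_y\le\ell^2$ for $y\in I$.
\begin{enumerate}
\item Before each shake of a test in $I$, one has $e_y\le81\ell^2$ for all $y\in I$.
\item If every test in $I$ has gain at most $\kappa^4\ell^2$, then
\begin{equation}\label{eq:quiet}
|S_{ay}S_{ac}D^i_{yc}|\le4\kappa\ell\qquad(a,y,c\in I,\ i\le3).
\end{equation}
\end{enumerate}
\end{lemm}

\begin{proof}
After a shake at $y$ we have $e_y'\le2e_y$. For $a\ne y$, \eqref{eq:update} and Minkowski's inequality give
\[
\sqrt{e_a'}\le\sqrt{2e_a}+|P_{ay}|\bigl(\sqrt{\tau_y}\,\|x_a-x_y\|+\sqrt{e_y}\bigr)\le3\max(\sqrt{e_a},\sqrt{e_y}).
\]
This proves (1).

For (2), drop the index $i$ and put $\delta=\kappa^2\ell$. Adding a constant to $x$ does not change $D$. To compute the effect of a move at $y$, we may therefore take $x_y=0$ in $D=Px+xP-2PxP$. By \eqref{eq:update},
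\begin{equation}\label{eq:Dupdate}
D'_{ac}=D_{ac}-\zeta(P_{ay}D_{yc}+D_{ay}P_{yc})+\zeta^2P_{ay}P_{yc}D_{yy}\qquad(a,c\ne y).
\end{equation}
By \eqref{eq:energy} and \eqref{eq:D}, a test ending at $a$ has gain at least $\frac14\E D_{aa}^2$, with $D_{aa}$ evaluated just before the last shake. Also, the second moment of a function of $\zeta=\pm1$ is at least the square of its odd part. The tests $(y)$ and $(y,a)$ therefore give
\begin{equation}\label{eq:low}
|D_{yy}|\le2\delta,\qquad|P_{ay}D_{ay}|\le\delta\quad(a\ne y).
\end{equation}
This proves \eqref{eq:quiet} when two of the modes coincide.

For distinct modes, the test $(y,c,a)$ gives in the same way $\E(P'_{ac}D'_{ac})^2\le\delta^2$, where the primes refer to the shake at $y$. By \eqref{eq:update} and \eqref{eq:Dupdate}, the odd part of $P'_{ac}D'_{ac}$ is
\[
-\zeta\bigl(P_{ac}P_{ay}D_{yc}+P_{yc}\,\rho\bigr),\qquad
\rho=P_{ac}D_{ay}+P_{ay}D_{ac}+P_{ay}^2P_{yc}D_{yy}.
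\]
Off-diagonal entries of $P$ have modulus at most $1/2$, and the entries of $D$ above have modulus at most $\ell$. So $|\rho|\le2\ell$. Multiplying by $|D_{yc}|$ and using \eqref{eq:low}, we get
\[
|P_{ac}P_{ay}|D_{yc}^2\le\delta\ell+2\ell\delta .
\]
Hence $|P_{ac}P_{ay}D_{yc}|\le\kappa\ell$, which is \eqref{eq:quiet}.
\end{proof}

\section{Decay of the annular conductance}

In this section all boxes are centred at the origin.

\begin{prop}\label{prop:annulus}
Let $\sigma\ge1$, and let $M\ge2$ and $R\ge10M2^{M^{82}}$ be integers. Suppose that each site $z\in\Lambda_{8R}$ carries at most $\sigma$ modes and satisfies
\begin{equation}\label{eq:H}
\sum_{a:z_a=z}\ \sum_cT_{ac}\min(|z_a-z_c|,R)^4\le\sigma .
\end{equation}
Then, with $\Omega=\Lambda_{4R}\setminus\Lambda_R$,
\[
\E\bigl\|P^\Omega_{\Lambda_R,\ \cX\setminus\Lambda_{4R}}\bigr\|^2\le C\sigma^2M^{-1/2}.
\]
\end{prop}

Nothing is assumed about edges outside $\Lambda_{8R}$, so we collapse that region to a point. Put
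\[
x_a=\Bigl(\min\bigl(1,(8-|z_a|/R)_+\bigr)z_a,\ \ \min\bigl(R,(|z_a|-6R)_+\bigr)\Bigr)\in\R^3 .
\]
Then $x_a=(z_a,0)$ on $\Lambda_{6R}$, and $x$ is constant outside $\Lambda_{8R}$. For all $a,c$ we have $\|x_a-x_c\|\le C\min(|z_a-z_c|,R)$. Conversely,
\begin{equation}\label{eq:embed}
\|x_a-x_c\|\ge\min(|z_a-z_c|,R)\qquad(a\in\Lambda_{4R}).
\end{equation}
By \eqref{eq:H}, the initial kernel satisfies
\begin{equation}\label{eq:init}
\cE(x)+\sum_{a,c}T_{ac}\|x_a-x_c\|^4\le C\sigma R^2 .
\end{equation}

\subsection{The order of observation}
Put $\theta=M^{-4}$ and $\kappa=M^{-20}$. We run stages $j=0,\dots,M^{82}-1$. In stage $j$, put $s=2^j$ and $\ell=Ms$, so that $\ell\le R/10$. Call $y\in\Omega$ \emph{marked} if it is not frozen and $e_y\le\ell^2\tau_y$. As long as one of the following operations is available, perform one, chosen by a fixed rule:
\begin{enumerate}
\item reveal an unfrozen $y\in\Omega$ with $e_y\le s^2\tau_y$;
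\item split, at level $\theta$, a marked $y$ with $\tau_y\le\theta$;
\item carry out a test among marked modes whose gain exceeds $\kappa^4\ell^2$.
\end{enumerate}
The first two operations freeze a mode with probability at least $3/4$. The third lowers the nonnegative supermartingale $\cE(x)$ by a fixed amount in mean. So each stage has a finite expected number of moves. All quantities followed below are bounded, and optional stopping applies.

At the end of a stage, \eqref{eq:quiet} holds for the marked modes, and each of them satisfies
\begin{equation}\label{eq:marked}
e_y>s^2\theta=M^{-6}\ell^2 .
\end{equation}
Let $\mathcal L_j$ be the expectation of $\sum ve_y^2$, summed over all moves of stages $0,\dots,j$. Here $e_y$ is evaluated just before the move.

\begin{lemm}\label{lem:leak}
There is a deterministic $j<M^{82}$ with $\mathcal L_j\le C\sigma4^jR^2$.
\end{lemm}

\begin{proof}
Put $n=\sum_{y\in\Omega}\tau_y$ and $n_\theta=\sum_{y\in\Omega}\min(\tau_y,\theta)$. Both are supermartingales, by \eqref{eq:tau} and Jensen's inequality. In mean, any move at $y$ lowers $n$ by at least $v\tau_y^2$. By \eqref{eq:split}, a split lowers $n_\theta$ by at least $v\tau_y^2/(22\theta)$.

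At the start of stage $j\ge1$, every $y\in\Omega$ has $\tau_y\le4e_y/s^2$. By \eqref{eq:init}, at that time
\[
\E n_\theta\le\E n\le C\sigma R^2/s^2 .
\]
This also holds for $j=0$, by counting modes. A reveal has $ve_y^2\le s^4v\tau_y^2$, and a split has $ve_y^2\le\ell^4v\tau_y^2$. Since $\theta\ell^4=s^4$, the reveals and splits of stage $j$ contribute at most $C\sigma s^2R^2$.

Let $\Delta_j$ be the expected decrease of $\cE(x)$ during stage $j$. The expected number of tests in that stage is at most $\Delta_j/(\kappa^4\ell^2)$. By Lemma~\ref{lem:three}, each contributes at most $C\ell^4$. Hence
\[
4^{-j}\mathcal L_j\le C\sigma R^2+CM^{82}\sum_{i\le j}4^{i-j}\Delta_i .
\]
Average over $j<M^{82}$, and use $\sum_i\Delta_i\le C\sigma R^2$.
\end{proof}

We stop at the end of this stage $j$. From now on, $s$ and $\ell$ are the values for that stage.

\subsection{Long edges and local energies}
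Call an edge \emph{long} if $\|x_a-x_c\|>\ell/2$. Let $\bar e_a$ be the part of $e_a$ carried by long edges, and put $Y=\sum_a\bar e_a$.

Tile $\Z^2$ by squares $Q$ of side $\ell$. For odd $k$, let $Q_k$ be the concentric union of $k\times k$ tiles. A tile is a \emph{cell} if $Q_9\subset\Omega$. For each cell, choose a $C$-Lipschitz map $F_Q:\Z^2\to\R^2$ that is a translation on $Q_7$ and vanishes outside $Q_9$. Put $\cE_Q=\cE(F_Q)$.

\begin{lemm}\label{lem:moments}
At the stopping time, $\E Y\le C\sigma R^2/M$ and $\E\sum_Q\cE_Q^2\le C\sigma^2\ell^2R^2$.
\end{lemm}

\begin{proof}
Put $\mu=\ell/10$ and $F=(\mu e^{\mathrm ix^k/\mu})_{k\le3}\in\mathbb C^3=\R^6$. For an edge with $\|x_a-x_c\|=r$,
\[
\max(0,r^2-12\mu^2)\le r^2-\|F_a-F_c\|^2\le r^4/(12\mu^2).
\]
So the difference $d=\cE(x)-\cE(F)$ satisfies $Y\le4d$. By \eqref{eq:init}, initially $d\le C\sigma R^2/\ell^2$.

Taylor's formula gives $\|m_y(F)\|\le\|m_y\|+e_y/(2\mu)$. By \eqref{eq:energy}, a move raises $d$ in mean by at most
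\[
v\bigl(\|m_y\|e_y/\mu+e_y^2/(4\mu^2)\bigr).
\]
Also $\E\sum v\|m_y\|^2\le C\sigma R^2$, since this is the total expected decrease of $\cE(x)$. Cauchy--Schwarz and Lemma~\ref{lem:leak} now give
\[
\E d\le C\sigma R^2\bigl(\ell^{-2}+s/\ell+s^2/\ell^2\bigr)\le C\sigma R^2/M .
\]

For the second bound, \eqref{eq:H} gives $\cE_Q\le C\sigma\ell^2$ initially. By \eqref{eq:energy}, $\cE_Q$ is at most its initial value plus the martingale $\sum\zeta\nu_y(F_Q)$. The second moment of this martingale is at most $\E\sum ve_y(F_Q)^2$. The supports of the $F_Q$ have bounded overlap, so \eqref{eq:embed} gives $\sum_Qe_y(F_Q)\le Ce_y$. There are at most $CR^2/\ell^2$ cells. Hence $\E\sum_Q\cE_Q^2\le C\sigma^2\ell^2R^2+C\mathcal L_j$.
\end{proof}

\subsection{The energy of one cell}
Put $X_Q=\sum_{y\in Q}e_y$ and $Y_Q=\sum_{a\in Q_5}\bar e_a$.

\begin{lemm}\label{lem:cell}
Put $\lambda=M^{1/2}$. At the stopping time, every cell satisfies
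\[
X_Q\le C\bigl(\ell^2/\lambda+\lambda Y_Q+\cE_Q^2/(\lambda\ell^2)\bigr).
\]
\end{lemm}

\begin{proof}
Let $I_1,I_3,I_5$ be the sets of marked modes in $Q,Q_3,Q_5$, and put $N=|I_5|$. An unmarked mode $a\in\Omega$ has $e_a\ge\ell^2\tau_a$, while its short edges contribute at most $\ell^2\tau_a/4$. Thus
\begin{equation}\label{eq:unmarked}
\sum_{a\in Q_5\setminus I_5}e_a\le\tfrac43Y_Q .
\end{equation}
Edges from $Q$ to the outside of $Q_3$ are long. Therefore
\[
X_Q\le\sum_i\|K^i_{I_1I_3}\|^2+4Y_Q .
\]

Fix $i$ and drop it from the notation. By \eqref{eq:D}, $-K_{I_1I_3}=D_{I_1I_5}S_{I_5I_3}+Z$, where
\[
Z=D_{I_1,\,Q_5\setminus I_5}S_{Q_5\setminus I_5,\,I_3}+D_{I_1,\,\cX\setminus Q_5}S_{\cX\setminus Q_5,\,I_3}.
\]
For the first term, use \eqref{eq:unmarked}, the symmetry of $D$ and the orthogonality of $S$. For the second, note that edges from $Q_3$ to the outside of $Q_5$ have length at least $\ell$. This gives
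\[
\|Z\|^2\le CY_Q+CX_QY_Q/\ell^2 .
\]
For $y\in I_1$ and $a\in I_3$ we have $|K_{ya}|\le\ell|S_{ay}|$. By \eqref{eq:quiet},
\[
|\langle K_{I_1I_3},D_{I_1I_5}S_{I_5I_3}\rangle|
\le\ell\sum_{a,y,c\in I_5}|S_{ay}D_{yc}S_{ca}|\le4\kappa\ell^2N^3 .
\]
It follows that $\|K_{I_1I_3}\|^2\le8\kappa\ell^2N^3+\|Z\|^2$, and so
\begin{equation}\label{eq:cell}
X_Q\le C\kappa\ell^2N^3+CY_Q(1+X_Q/\ell^2).
\end{equation}

Short edges from $Q_5$ stay in $Q_7$. Hence
\begin{equation}\label{eq:crude}
X_Q\le\sum_{a\in Q_5}e_a\le2\cE_Q+Y_Q .
\end{equation}
Suppose first that $\cE_Q\le\lambda\ell^2$ and $Y_Q\le\ell^2$. Then $X_Q\le3\lambda\ell^2$, and $N\le3\lambda M^6$ by \eqref{eq:marked}. Since $\kappa\lambda^3M^{18}=1/\lambda$, the claim follows from \eqref{eq:cell}. Otherwise $\cE_Q\le\cE_Q^2/(\lambda\ell^2)+\lambda Y_Q$, and it follows from \eqref{eq:crude}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:annulus}]
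Put $h_a=\min(1,(3-|z_a|/R)_+)$. By \eqref{eq:embed}, $|h_a-h_c|\le\|x_a-x_c\|/R$. If $h$ varies along a short edge, both endpoints of that edge lie in cells. Also $\sum_QY_Q\le25Y$. Lemmas~\ref{lem:moments} and~\ref{lem:cell} therefore give, at the stopping time,
\[
\E\,\cE(h)\le R^{-2}\,\E\Bigl[Y+\sum_QX_Q\Bigr]\le C\sigma^2M^{-1/2}.
\]
All our observations depend on $\eta$ only through $\eta\cap\Omega$. By \eqref{eq:var} and the law of total variance,
\[
\E\,\cE(h)\ge\E\operatorname{Var}\Bigl(\sum_ah_a\eta_a\Bigm|\eta\cap\Omega\Bigr)=\E\bigl\|P^\Omega_{\Lambda_R,\ \cX\setminus\Lambda_{4R}}\bigr\|^2 .\qedhere
\]
\end{proof}

\section{From the annulus to exponential decay}

Assume the hypotheses of Theorem~\ref{th:main}. Take $M=\lceil C_0g^{32}\rceil$, with $C_0$ a large absolute constant, and $R=10M2^{M^{82}}$. Then $R\le\exp(Cg^C)$.

Fix a mode $b$. For a box $\Lambda$ not containing $b$, let $P^{[\Lambda]}$ be the kernel after revealing all modes outside $\Lambda\cup\{b\}$. Put
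\[
\Phi(\Lambda)=\E\|P^{[\Lambda]}_{\Lambda b}\|=\E\sqrt{\tau_b(P^{[\Lambda]})}.
\]
By \eqref{eq:update} and \eqref{eq:tau}, revealing modes makes $\tau_b$ a supermartingale, and the entries between unrevealed modes martingales.

\subsection{Screening of the exterior}
Revealing the exterior of a box may, with small probability, destroy the decay of the kernel inside it. We control this scale by scale.

Centre all boxes at a site $z$ with $|z-z_b|>16R$. Put $r_k=2^k\cdot16R$ and $\delta_k=e^{-r_k/(8g)}$, and let $k_*$ be the largest $k$ with $r_k<|z-z_b|$. For $0\le k\le k_*$, put
\[
P_k=P^{[\Lambda_{r_k}]},\qquad\Phi_k=\Phi(\Lambda_{r_k}),\qquad I_k=\Lambda_{r_k/2}.
\]
Also put $P_{k_*+1}=P$ and $\Phi_{k_*+1}=1$. Let $\mathcal F_k$ be generated by the outcomes defining $P_k$, and put $t_k=\tau_b(P_k)^{1/2}$. Finally, let $\mathcal H_k$ be the event
\[
\|(P_i-P)_{I_i,\cX}\|\le\delta_i\qquad\text{for all }k\le i\le k_* .
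\]

\begin{lemm}\label{lem:screen}
For $0\le k\le k_*$ we have $\PP(\mathcal H_k^c\mid\mathcal F_{k+1})\le\delta_k^{1/2}$ on $\mathcal H_{k+1}$. Moreover,
\begin{equation}\label{eq:direct}
\E\bigl[\|(P_0)_{I_0b}\|;\mathcal H_0\bigr]\le7\sum_{k=0}^{k_*}\delta_k^2\,\Phi_{k+1}.
\end{equation}
\end{lemm}

\begin{proof}
As $R$ is large compared with $g^2$, the decay of $P$ gives $\|P_{I_k,\,\cX\setminus\Lambda_{r_k}}\|\le\delta_k^2$. Let $W$ be the set revealed in passing from $P_{k+1}$ to $P_k$. Since $\delta_{k+1}=\delta_k^2$, on $\mathcal H_{k+1}$ we have $\|(P_{k+1})_{I_kW}\|\le2\delta_k^2$.

In the rows $I_k$, the columns of $W$ become zero. Apply Lemma~\ref{lem:glue} to each of the at most $Cgr_k^2$ unrevealed columns. On $\mathcal H_{k+1}$ this gives
\[
\E\bigl[\|(P_k-P_{k+1})_{I_k,\cX}\|\bigm|\mathcal F_{k+1}\bigr]\le Cgr_k^2\delta_k^2 .
\]
Markov's inequality proves the first claim.

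For the column $b$, the same lemma gives the bound $6\delta_k^2t_{k+1}$. Sum over $k$ and add $\|P_{I_0b}\|\le\delta_{k_*}^2$ to obtain \eqref{eq:direct}.
\end{proof}

\subsection{Simon--Lieb argument}
Put $A=\Lambda_R$ and $t_*=\|P^{[A]}_{Ab}\|$. By the supermartingale property, Cauchy--Schwarz and Lemma~\ref{lem:screen},
\begin{equation}\label{eq:bad}
\E[t_*;\mathcal H_0^c]\le\sum_{k=0}^{k_*}\E[t_k;\mathcal H_{k+1}\setminus\mathcal H_k]\le\sum_{k=0}^{k_*}\delta_k^{1/4}\Phi_{k+1}.
\end{equation}

Now condition on $\mathcal F_0$ and suppose that $\mathcal H_0$ holds. Since $I_0=\Lambda_{8R}$ and $\delta_0=e^{-2R/g}$, the kernel $P_0$ satisfies \eqref{eq:H} with $\sigma=Cg^8$. Reveal $\Lambda_{4R}\setminus A$ and call the resulting kernel $\widetilde P$. Put $W=\Lambda_{16R}\setminus\Lambda_{4R}$. Proposition~\ref{prop:annulus}, \eqref{eq:tau} and Lemma~\ref{lem:glue} give, respectively,
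\[
\E\|\widetilde P_{AW}\|^2\le\varepsilon:=Cg^{16}M^{-1/2},\qquad
\E\|\widetilde P_{Wb}\|^2\le t_0^2,\qquad
\E\|\widetilde P_{Ab}\|\le CgR\,\|(P_0)_{I_0b}\| .
\]
Next reveal $W$. Lemma~\ref{lem:glue} and Cauchy--Schwarz yield
\[
\E[t_*\mid\mathcal F_0]\le CgR\,\|(P_0)_{I_0b}\|+3\sqrt\varepsilon\,t_0\qquad\text{on }\mathcal H_0 .
\]
Combine this with \eqref{eq:direct} and \eqref{eq:bad}. The factor $CgR$ is absorbed by $\delta_k^2$, and we obtain
\begin{equation}\label{eq:SL}
\Phi(\Lambda_R)\le3\sqrt\varepsilon\,\Phi_0+2\sum_{k=0}^{k_*}\delta_k^{1/4}\Phi_{k+1}.
\end{equation}

Define $\varphi(z)=\Phi(\Lambda_R(z))$ if $|z-z_b|>R$, and $\varphi(z)=1$ otherwise. The box $\Lambda_{r_k}(z)$ is a union of $(r_k/R)^2$ translates of $\Lambda_R$. The triangle inequality and Jensen's inequality for the martingale entries give
\[
\Phi_k\le(r_k/R)^2\max_{|z'-z|\le r_k}\varphi(z')\qquad(k\le k_*).
\]
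This also holds for $k=k_*+1$, by taking $z'=z_b$.

Let $\Psi=\sup_z\varphi(z)e^{|z-z_b|/R}$, which is finite because $\cX$ is finite. For $|z-z_b|>16R$, \eqref{eq:SL} gives
\[
\varphi(z)e^{|z-z_b|/R}\le\Psi\Bigl(768e^{16}\sqrt\varepsilon+2\sum_{k\ge0}\delta_k^{1/4}(r_{k+1}/R)^2e^{r_{k+1}/R}\Bigr)\le\frac\Psi2,
\]
provided $C_0$ is large enough. Hence $\Psi\le e^{16}$.

Finally, let $a,b\notin\Omega$ with $|z_a-z_b|>R$. Jensen's inequality and the supermartingale property give
\[
\E|P^\Omega_{ab}|\le\E\bigl|P^{\cX\setminus\{a,b\}}_{ab}\bigr|\le\varphi(z_a)\le e^{16}e^{-|z_a-z_b|/R}.
\]
The bound is trivial for closer modes. This proves Theorem~\ref{th:main}.\qed

\subsection{The Green function}
Place a column mode and a row mode at each site of $V$, and take $\cU=\{(u,Bu):u\in\R^V\}$. Then $\cU^\perp=\{(-B^{\mathsf T}w,w):w\in\R^V\}$, so \eqref{eq:current} holds with $\Gamma$ equal to $B$ from columns to rows. By Lemma~\ref{lem:CT}, Theorem~\ref{th:main} applies with $g=45\lambda$.

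Let $I$ be the set of occupied rows and $J$ the set of empty columns. By the Cauchy--Binet formula, $(I,J)$ has law $(\det B_{IJ})^2/\mathcal Z$, where $\mathcal Z=\det(1+B^{\mathsf T}B)$.

Let $a$ be row $i$, let $b$ be column $j$, and reveal all other modes. Either $a$ and $b$ are then frozen, or two configurations remain, $(I,J)$ and $(I\setminus i,J\setminus j)$. If $\alpha$ and $\beta$ are their minors, then $|P^\Omega_{ab}|=|\alpha\beta|/(\alpha^2+\beta^2)$. By Cramer's rule,
\[
\E|P^\Omega_{ab}|=\frac1{\mathcal Z}\sum_{I\ni i,\,J\ni j}|\det B_{IJ}\,\det B_{I\setminus i,J\setminus j}|
=\E\bigl[\,|(B_{IJ})^{-1}(j,i)|;\ i\in I,\ j\in J\bigr].
\]
This proves Theorem~\ref{th:green}.\qed

\subsection{The monitored chain}
Let $\mathsf l(j,k)$ and $\mathsf g(j,k)$ be the initially empty and initially occupied modes coupled to site $j$ at step $k$. Their measurement commutes with all later operations, so we postpone it to the end. In the maximally mixed case, purify the initial state by reference modes $o_j$, with occupied space spanned by the vectors $\delta_j+\delta_{o_j}$.

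Condition on the outcomes of all operations (2). The joint final state is a Slater determinant with a real occupied space $\cU$. The state of interest has kernel $P^\Omega$, where $\Omega$ is the set of all modes $\mathsf l$ and $\mathsf g$. We check \eqref{eq:current} for $\cU$.

Vectors $u\in\cU$ and $w\in\cU^\perp$ can be traced back to vectors in the occupied space and in its complement at every earlier moment. This is clear for orthogonal transformations. A measurement at $j$ with outcome $1$ replaces the occupied space by its subspace $\{u_j=0\}$ together with $\delta_j$. It replaces the complement by its image under setting $w_j=0$. Outcome $0$ exchanges these two roles. In both cases the predecessors differ from $u,w$ only at $j$, and $u_jw_j=0$ before and after. Thus every operation preserves the sum of $u_aw_a$ over the modes on which it acts.

Let $\mathcal J_{j,k}$ be the value of $u_jw_j$ between the two rotations of step $k$. The vector $u$ vanishes on a fresh empty mode, and $w$ vanishes on a fresh occupied mode. At that moment, therefore,
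\[
u_{\mathsf l(j,k)}=\sqrt{\epsilon/(1-\epsilon)}\;u_j,\qquad w_{\mathsf g(j,k)}=\sqrt\epsilon\;w_j,
\]
with the usual orientation of the rotations. Hence
\[
\mathcal J_{j,k}=\frac{\sqrt{1-\epsilon}}\epsilon\;w_{\mathsf g(j,k)}u_{\mathsf l(j,k)} .
\]

For each block $\beta$ of step $k$, place the modes $\mathsf g(j,k-1)$ and $\mathsf l(j,k)$, $j\in\beta$, at the site $(\min\beta,k)$. For $k=1$, the reference modes, if present, take the place of $\mathsf g(j,0)$. For $k=t+1$, use singleton blocks, with the chain modes in place of $\mathsf l(j,t+1)$. Each site carries at most four modes.

Set $\mathcal J_{j,0}=\mathcal J_{j,t+1}=0$. Initially $u_jw_j=0$ for a particle configuration, and $u_jw_j+u_{o_j}w_{o_j}=0$ in the mixed case. The conservation law therefore reads
\[
\sum_{a:\,z_a=(\min\beta,k)}u_aw_a=\sum_{j\in\beta}(\mathcal J_{j,k-1}-\mathcal J_{j,k}).
\]
Summation by parts gives \eqref{eq:current}, with $\Gamma_{\mathsf g(j,k),\mathsf l(j,k)}=\sqrt{1-\epsilon}/\epsilon$ and all other entries zero. By Lemma~\ref{lem:CT}, Theorem~\ref{th:main} applies with $g=5/\epsilon$, uniformly in the outcomes on which we conditioned. This proves the bound on $\langle c_i^\dagger c_j\rangle_t$.

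The entropy of a set $A$ in a Slater determinant with kernel $P$ is $\operatorname{tr}\mathsf h(P_{AA})$, where
\[
\mathsf h(p)=-p\log p-(1-p)\log(1-p)\le2\sqrt{p(1-p)} .
\]
Since $P_{AA}(1-P_{AA})=P_{AA^c}P_{A^cA}$, this entropy is at most twice the trace norm of $P_{AA^c}$. It is therefore at most $2\sum_{a\in A,\,c\notin A}|P_{ac}|$.

For an interval $A$, the expectation of this sum for $P^\Omega$ is at most $C\xi^2$. In the mixed case take $A$ to be the whole chain. The mode $o_i$ lies at distance at least $\max(t,|i-j|-1)$ from the final chain mode $j$. The expected entropy is thus at most $CL(t+\xi)e^{-t/\xi}$. Doubling $\xi$ completes the proof of Theorem~\ref{th:chain}.\qed

\end{document}
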